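\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\p}{\partial_x}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title[Defocusing Fractional KdV Equations]{Global Regularity for Defocusing Fractional KdV Equations up to the Energy-Critical Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the defocusing generalized Korteweg--de Vries equation with weak dispersion, $u_t=\p(|D|^\alpha u+u^p)$, on the line. We prove that $H^s$ data of any size, $s>3/2$, give global solutions, and that all data in the energy space give a global solution which is continuous in that space and conserves energy. These results hold for odd $p\geq5$ and $\frac{p-1}{p+1}\leq\alpha<1$, which is the whole energy-subcritical range below $\alpha=1$ together with the energy-critical endpoint. To our knowledge, earlier global regularity results for large data and these powers require $\alpha\geq1$.
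\end{abstract}

\maketitle

\section{Introduction}

We consider the defocusing generalized fractional Korteweg--de Vries equation,
\begin{equation}\label{eq}
u_t=\p\left(D^\alpha u+u^p\right),\qquad u:\R\times\R\to\R,
\end{equation}
where $D^\alpha$ has symbol $|\xi|^\alpha$ and $p$ is odd. This is the generalized KdV equation if $\alpha=2$ and the generalized Benjamin--Ono equation if $\alpha=1$. Equations of this type with $\alpha<1$ are the standard models for asking how much dispersion is needed to stop a scalar conservation law from forming shocks \cite{LPS,KS,KSW}.

For $\alpha\geq1$ the theory is well developed. Well-posedness in the energy space is due to Kenig, Ponce and Vega for $\alpha=2$ \cite{KPV}. For $\alpha=1$ and high powers it is due to Molinet and Ribaud \cite{MR}, with critical results by Vento \cite{V}. Intermediate exponents are treated in \cite{FLP}. These proofs use the local smoothing effect to recover the derivative in the nonlinearity.

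For $\alpha<1$ local smoothing recovers less than one derivative, and the problem is quasilinear. With a quadratic nonlinearity, Linares, Pilod and Saut went below the classical threshold $s>3/2$ \cite{LPS}, and Molinet, Pilod and Vento obtained global well-posedness for $\alpha>6/7$ \cite{MPV}. With a cubic nonlinearity, there are global results for small localized data \cite{SW} and numerical studies for large data \cite{KSW}. Ifrim and Tataru have treated small data without localization for a broad class of phase-invariant cubic flows \cite{IT1,IT4}. None of these works covers large data for \eqref{eq} with $p\geq5$ and $\alpha<1$.

The natural range for this question is dictated by the energy,
\[
E(u)=\int\frac12|D^{\alpha/2}u|^2+\frac{u^{p+1}}{p+1}\,dx,
\]
which is conserved along with the mass $\|u\|_2^2$. The equation is invariant under
\begin{equation}\label{scaling}
u^{[\lambda]}(t,x)=\lambda^{-\alpha/(p-1)}u(\lambda^{-1-\alpha}t,\lambda^{-1}x).
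\end{equation}
With $s_c=\frac12-\frac{\alpha}{p-1}$, this multiplies the mass by $\lambda^{2s_c}$ and the energy by $\lambda^{2s_c-\alpha}$. The problem is therefore energy-subcritical if $\alpha>\frac{p-1}{p+1}$ and energy-critical in the case of equality. We assume throughout that
\begin{equation}\label{range}
p\geq5\text{ is odd},\qquad \frac{p-1}{p+1}\leq\alpha<1.
\end{equation}
Our first main result is that no singularity forms in this range.

\begin{theorem}\label{main}
Assume \eqref{range}. Let $s>3/2$ and $u_0\in H^s(\R)$. Then \eqref{eq} has a unique solution $u\in C(\R;H^s)$ with $u(0)=u_0$.
\end{theorem}

No smallness or decay is assumed, even in the critical cases, the first of which is $p=5$, $\alpha=2/3$. Our second result concerns data which only have finite mass and energy.

\begin{theorem}\label{rough}
Assume \eqref{range}, and let $u_0\in H^{\alpha/2}(\R)$. Then \eqref{eq} has a distributional solution $u\in C(\R;H^{\alpha/2})$ with $u(0)=u_0$ which conserves mass and energy.
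\end{theorem}

Both theorems follow from one estimate for the mass above a frequency $\lambda$. It requires this mass to be small compared with $\lambda^{-\alpha}$, but it allows the \emph{energy} above $\lambda$ to be large. We can therefore run it backward from a possible blow-up time $T$. The $L^2$ limit of the solution at $T$ has finite energy, so its mass above $\lambda$ is $o(\lambda^{-\alpha})$. The estimate carries this smallness to an interval $[T-\tau,T)$, for all large $\lambda$ at once. Run forward, it then propagates regularity up to $T$.

The estimate is proved with interaction Morawetz functionals, and several of its ingredients come from earlier work. The positivity for large data is a localized, fractional version of Tao's monotonicity formula for the generalized KdV equation \cite{T}. Dodson put that formula in interaction form \cite{Do}, and Kim and Kwon extended it to $\alpha=1$ \cite{KK}. Restricting a Morawetz estimate to high frequencies, and using it to show that their mass is almost conserved, goes back to Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}. Deriving bilinear estimates from density-flux identities follows Planchon and Vega \cite{PV} and Ifrim and Tataru \cite{IT1,IT4}. Unlike \cite{CKSTT,Do,KK}, we use neither minimal counterexamples nor a stability theory at low regularity.

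Section 2 collects linear estimates. In Section 3 we prove the estimate for the high-frequency mass, and in Section 4 we deduce the two theorems. Section 5 contains some closing remarks.

\section{Preliminary Results}

Let $\zeta$ be smooth and even, with $0\leq\zeta\leq1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $\lambda\in2^{\mathbb Z}$, let $P_\lambda$ have symbol $\zeta(\xi/\lambda)$, and put
\[
f_{\leq\lambda}=P_\lambda f,\qquad f_{>\lambda}=f-P_\lambda f,\qquad f_\lambda=P_\lambda f-P_{\lambda/2}f.
\]
All frequency parameters are dyadic. The \emph{spectrum} of $f$ is the support of $\hat f$, and $f^\pm$ are the positive and negative frequency parts of $f$. Given $u$, we write
\[
\varrho_\nu=|D^{\alpha/2}u_{>\nu}|^2,\qquad \ell_\nu=|D^{\alpha/2}u_{\leq\nu}|^2.
\]

We take local averages with a slowly decaying weight:
\[
\av{F}=\chi_0*F,\qquad \chi_0(x)=(1+|x|)^{-1-\alpha/4}.
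\]
We have $\chi_0*\chi_0\lesssim\chi_0$ and $\chi_0(x+y)\leq(1+|y|)^2\chi_0(x)$. For $q\geq1$, Jensen's inequality then gives
\begin{equation}\label{avg}
\av{|k*f|^q}\lesssim\av{|f|^q}
\end{equation}
if $|k|\lesssim\chi_0$, or if $k$ is a measure with $\int(1+|y|)^2\,d|k|\lesssim1$. This covers $D^\beta P_\nu$ for $\beta\geq\alpha/2$, and $\p D^{-\alpha/2}P_\nu$. If $f$ has spectrum in a fixed compact set, then also
\begin{equation}\label{point}
|f(x+y)|^q\lesssim(1+|y|)^2\av{|f|^q}(x).
\end{equation}
We use \eqref{avg} and \eqref{point} without further comment.

We also need the following fact in two variables.
\begin{itemize}
\item[(M)] A Fourier multiplier on $\R^2$ whose symbol and first derivatives are bounded is bounded on $L^2(\chi_0((x-y)/L)\,dx\,dy)$, uniformly in $L\geq1$.
\end{itemize}
Indeed, its commutator with $x-y$ is bounded on $L^2$. This gives the claim for the weight $1+(x-y)^2/L^2$, and (M) follows by duality and interpolation.

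\begin{lemma}\label{sobolev}
Fix $\nu$, and let $I$ be a unit interval containing $x$. Then
\[
\|u_{>\nu}\|_{L^{p+1}(I)}^2\lesssim\av{\varrho_\nu}(x).
\]
If $2\leq q<p+1$, there is $c>0$ such that $\|u_{>R}\|_{L^q(I)}^2\lesssim R^{-c}\av{\varrho_\nu}(x)$ for all $R\geq\nu$.
\end{lemma}

\begin{proof}
We have $u_{>R}=k*D^{\alpha/2}u_{>\nu}$ with $|k(y)|\lesssim|y|^{\alpha/2-1}(1+R|y|)^{-10}$. By \eqref{range}, $p+1\leq2/(1-\alpha)$. Split $D^{\alpha/2}u_{>\nu}$ over unit intervals, and apply the Hardy--Littlewood--Sobolev inequality for the first bound and Young's inequality for the second.
\end{proof}

We now introduce the Morawetz weights. Fix an even Schwartz function $k_0\geq0$ with integral $1$ and spectrum in $[-1,1]$. For large $L$, let $\phi(x)=L^{-1}(\chi_0*k_0)(x/L)$. Then
\[
\phi\approx L^{-1}\chi_0(\cdot/L),\qquad|\phi^{(j)}|\lesssim L^{-j}\phi,\qquad|D^\alpha\phi|\lesssim L^{-\alpha}\phi.
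\]
Let $B$ be the odd primitive of $\phi$, and let $\phi_z,B_z$ be the translates of $\phi,B$ by $z$. Put $F[z]=\int\phi_zF\,dx$, $A=B*\phi$ and $\chi=A'=\phi*\phi\approx\phi$. All these weights have spectrum in $[-1/L,1/L]$. Define
\[
\mathcal I(F,G)=\iint A(x-y)F(x)G(y)\,dx\,dy.
\]
We say that a density $F$ has \emph{flux} $j_F$ and \emph{source} $T_F$ if
\[
\frac{d}{dt}\int B_zF=-j_F(z)+\int B_zT_F\qquad\text{for all }z.
\]
Since $A(x-y)=\int B_z(x)\phi_z(y)\,dz=-\int\phi_z(x)B_z(y)\,dz$, we then have
\begin{equation}\label{interaction}
\frac{d}{dt}\mathcal I(F,G)=\int\big(F[z]j_G(z)-j_F(z)G[z]\big)\,dz+\int(A*G)T_F-\int(A*F)T_G.
\end{equation}

\begin{lemma}\label{comm}
The following hold for large $L$, with constants independent of $L$ and $z$.
\begin{itemize}
\item[(a)] If $h$ is real with spectrum in $|\xi|\geq1$, then
\[
\p[D^\alpha,B_z]h=\alpha\phi_zD^\alpha h+O\big(L^{-1}\phi_z\cdot(k*|h|)\big),
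\]
where $k\geq0$ is integrable and rapidly decreasing. Moreover,
\[
h^2[z]\lesssim|D^{\alpha/2}h|^2[z]\approx(hD^\alpha h)[z].
\]
\item[(b)] Let $\kappa\leq1$ and $\beta\in\{\alpha/2,\alpha\}$. If $f,g$ are real with spectrum in $|\xi|\leq2p\kappa$, then
\[
\Big|\int B_z\,(f\p D^\beta g+g\p D^\beta f)\Big|\lesssim\kappa^{\alpha/4}(f^2+g^2)[z].
\]
\end{itemize}
\end{lemma}

\begin{proof}
In (a) we may modify the symbols to be smooth and positive near $\xi=0$. The kernel of $D^\alpha$ is then $O(|y|^{-1-\alpha})$ and rapidly decreasing. Expand $B_z(y)-B_z(x)$ to first order at $x$. When $\p$ falls on $h$, the first order term gives $\alpha\phi_zD^\alpha h$. All other terms have kernels bounded by $L^{-1}\phi_z(x)|x-y|^{-\alpha}$ times a rapidly decreasing function of $x-y$, and $\alpha<1$. In the same way $|[D^{\alpha/2},\phi_z]h|\lesssim L^{-1}\phi_z\cdot(k*|h|)$, and $|h|\lesssim k*|D^{\alpha/2}h|$. These two bounds give the second claim.

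The integral in (b) is $\iint(B_z(x)-B_z(y))k(x-y)f(x)g(y)$, where now $|k(y)|\lesssim\kappa^{2+\beta}(1+\kappa|y|)^{-2-\beta}$. We have
\[
|B(x)-B(y)|\lesssim|x-y|(1+|x-y|/L)^{\alpha/4}\sqrt{\phi(x)\phi(y)}.
\]
If $|x-y|\leq(L+|x|+|y|)/10$ this is the mean value theorem, and otherwise the right side is $\gtrsim1$. Since $\int|y|(1+|y|)^{\alpha/4}|k|\lesssim\kappa^{\beta-\alpha/4}$, Young's inequality completes the proof.
\end{proof}

The last result of this section is a linear Morawetz estimate. Its error is bounded by a small multiple of the main term, even though that term degenerates for waves of equal speed. For real $f$, let
\[
\Theta_\beta[f](x,y)=(D_x^\beta-D_y^\beta)\big(f^+(x)f^-(y)\big).
\]

\begin{lemma}\label{linear}
Let $f\in H^{3/2}$ be real with spectrum in $|\xi|\geq\nu$. Let $\mathcal L[f]$ be the derivative of $\mathcal I(f^2,\frac12fD^\alpha f)$ along the flow $f_t=\p D^\alpha f$. For large $L$,
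\[
\mathcal L[f]\geq(1+\alpha-C_\nu/L)\iint\chi(x-y)|\Theta_\alpha[f]|^2.
\]
Moreover, if $X(z)=f^2[z]\,(D^\alpha f)^2[z]-\big((fD^\alpha f)[z]\big)^2$, then
\begin{equation}\label{variance}
\int X(z)\,dz\leq2\iint\chi(x-y)|\Theta_\alpha[f]|^2.
\end{equation}
\end{lemma}

\begin{proof}
Write $\Phi=f^+(x)f^-(y)$ and $\Theta=\Theta_\alpha[f]$. The weights annihilate products of two frequencies of the same sign. As $A$ is odd, the functional equals $-\operatorname{Re}\iint A(x-y)\Phi\overline\Theta$.

The function $\Phi$ is a superposition of waves $e^{i\xi x-i\eta y}$ with $\xi,\eta\geq\nu$. It solves $\Phi_t=iH\Phi$, where $H$ has symbol $\xi^{1+\alpha}-\eta^{1+\alpha}$, so
\[
\mathcal L[f]=-\operatorname{Re}\iint([A,iH]\Phi)\overline\Theta.
\]
Multiplication by $e^{i\theta(x-y)}$ shifts both $\xi$ and $\eta$ by $\theta$. Hence
\begin{gather*}
\mathcal L[f]=\frac{1+\alpha}{2\pi}\operatorname{Re}\int\hat\chi(\theta)\iint e^{i\theta(x-y)}\big(r(\theta,D)\Theta\big)\overline\Theta\,dx\,dy\,d\theta,\\
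r(\theta,\xi,\eta)=\int_0^1\frac{\sigma(\xi+\tau\theta,\eta+\tau\theta)}{\sigma(\xi,\eta)}\,d\tau,\\
\sigma(\xi,\eta)=\frac{\xi^\alpha-\eta^\alpha}{\xi-\eta}=\alpha\int_0^1(\eta+\tau(\xi-\eta))^{\alpha-1}d\tau.
\end{gather*}
For $\xi,\eta\geq\nu/4$, every derivative of $\sigma$ is $O(\sigma)$. So $r$ has bounded derivatives of all orders for $\xi,\eta\geq\nu/2$ and $|\theta|\leq\nu/4$, and $r=1$ at $\theta=0$. After inserting cutoffs we can write
\[
r=1+i\theta\int e^{i\theta z}r_z(\xi,\eta)\,dz,
\]
where the $C^1$ norm of $r_z$ decreases rapidly in $z$. The term $1$ gives the main term. The rest is a multiple of
\[
\operatorname{Re}\int\!\!\iint\chi'(x-y+z)\big(r_z(D)\Theta\big)\overline\Theta\,dx\,dy\,dz.
\]
Since $|\chi'(\cdot+z)|\lesssim L^{-1}(1+|z|)^2\chi$, the first claim follows from (M).

For the second, let $F=\phi_z^{1/2}f^+$, $G=\phi_z^{1/2}D^\alpha f^+$ and $c=\int F\overline G$. Then
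\[
X(z)=4\big(\|F\|_2^2\|G\|_2^2-(\operatorname{Re}c)^2\big)\leq4\big(\|F\|_2^2\|G\|_2^2-\operatorname{Re}(c^2)\big).
\]
The right side is $2\iint\phi_z(x)\phi_z(y)|\Theta|^2$, and we integrate in $z$.
\end{proof}

\section{Control of the high-frequency mass}

Let $u\in C(J;H^s)$, $s>3/2$, solve \eqref{eq} on a compact interval $J$. Since $s-\alpha>1/2$, this regularity justifies the integrations by parts below. For $F,G\geq0$ define the symmetric form
\[
\B(F,G)=\int_J\int\av{F}\,G\,dx\,dt.
\]
Let $\kappa\leq1/(128p)$ be a small dyadic constant, depending only on $p$ and $\alpha$, to be fixed in Step 4. We will control the quantity
\begin{multline*}
Z(u,J)=\sup_J\|u_{>1}\|_2^2+\B(\varrho_1,u^{p+1}+\ell_\kappa)\\
+\int_J\iint\chi_0(x-y)\big|\Theta_{\alpha/2}[u_{>1}]\big|^2dx\,dy\,dt.
\end{multline*}
Its analogue at frequency $\lambda$ is $Z_\lambda=\lambda^{-2s_c}Z(u^{[\lambda]},\lambda^{1+\alpha}J)$. The first term of $Z_\lambda$ is $\sup_J\|u_{>\lambda}\|_2^2$.

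\begin{theorem}\label{tail}
Let $E_0>0$ and $\gamma\geq2$ be given. There are $K,C\geq1$ and $\delta>0$ such that the following holds. If $E(u)\leq E_0$ and $\sup_J\|u_{>1/K}\|_2^2\leq\delta$, then for every $t_0\in J$,
\[
Z_1\leq C\|u_{>1}(t_0)\|_2^2+\tfrac12Y,\qquad Y:=\max_{1/K\leq\nu\leq1}\nu^\gamma Z_\nu.
\]
The constants do not depend on $J$.
\end{theorem}

The proof takes up the rest of this section. Implicit constants may depend on $E_0$, $\gamma$, and the fixed frequencies, multipliers and weights under discussion. They do not depend on $u$, $J$, $K$ or $\delta$. We choose $K$ and $\delta$ last. In particular $Z_\nu\lesssim Y$ for each fixed $\nu\leq1$. We write $o(1)$ for a quantity that can be made as small as we like by taking $K$ large and $\delta$ small, and $o(Y)$ for $o(1)Y$. Our goal is
\begin{equation}\label{goal}
Z_1\lesssim\|u_{>1}(t_0)\|_2^2+o(Y).
\end{equation}

A \emph{band} is a function $Qu$, where $Q$ has a fixed smooth symbol with compact support in $\R\setminus\{0\}$. Bands are $o(1)$ in $L^2\cap L^\infty$. By Bernstein's inequality $\|u_{\leq1/K}\|_\infty\lesssim K^{-(1-\alpha)/2}$. So $u_{\leq\nu}$ and $D^\alpha u_{\leq\nu}$ are $o(1)$ in $L^\infty$ for fixed $\nu$. The energy bound also gives $\av{\varrho_\nu}+\av{u^{p+1}}\lesssim1$.

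\medskip
\noindent{\bf Step 1:} Space-time bounds in terms of $Y$.

\begin{lemma}\label{basic}
Fix $\nu$ and bands $w,w_1,w_2$, where $w_1$ has positive and $w_2$ has negative spectrum. Then
\begin{gather}
\B(\varrho_\nu,u^{p+1})+\B(\varrho_{4\nu},\ell_\nu)\lesssim Y,\label{b1}\\
\sup_{y}\,(1+|y|)^{-2}\big\|\p\big(w_1\,w_2(\cdot+y)\big)\big\|_{L^2(J\times\R)}^2\lesssim Y,\label{b2}\\
\B(\varrho_\nu,|w|^{p+1})=o(Y).\label{b3}
\end{gather}
\end{lemma}

\begin{proof}
Let $\lambda=\min(\nu,1)$. Since $\av{\varrho_\nu}+\av{\varrho_{4\nu}}\lesssim\av{\varrho_\lambda}$, both $\B(\varrho_\nu,u^{p+1})$ and $\B(\varrho_{4\nu},\ell_{\kappa\lambda})$ are $\lesssim Z_\lambda$. It remains to treat the band $g=D^{\alpha/2}(u_{\leq\nu}-u_{\leq\kappa\lambda})$. Its spectrum is separated from that of $u_{>4\nu}$. So for small fixed $\mu$, the function $D^{\alpha/2}u_{>4\nu}^+(x)g^-(y)$ is the image of $\Theta_{\alpha/2}[u_{>\mu}]$ under a multiplier as in (M). This proves \eqref{b1}.

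Likewise, for small fixed $\mu$, the function $(\partial_x+\partial_y)(w_1(x)w_2(y))$ is the convolution of $\Theta_{\alpha/2}[u_{>\mu}]$ with a Schwartz function. The reason is that $(\xi-\eta)/(\xi^{\alpha/2}-\eta^{\alpha/2})$ is smooth for $\xi,\eta>0$. Restricting to a line parallel to the diagonal and using Cauchy--Schwarz gives \eqref{b2}.

Apply the inequality $\int F^4\lesssim\|F\|_1^2\|F'\|_2^2$ to $F=|w^\pm|^2$. By \eqref{b2} we get $\int_J\int|w|^8=o(Y)$. Since $p+3\geq8$, every band satisfies $\int_J\int|w|^{p+3}=o(Y)$. Now write $u_{>\nu}$ as a band plus $u_{>4\nu'}$, where $\nu'\geq\nu$ exceeds all frequencies of $w$. By H\"older's inequality the band contributes $o(Y)$ to \eqref{b3}. The other part contributes at most $C\|w\|_\infty^{p-1}\B(\varrho_{4\nu'},\ell_{\nu'})=o(Y)$.
\end{proof}

By H\"older's inequality, \eqref{b1} and \eqref{b3} imply
\begin{equation}\label{b4}
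\B\big(\varrho_\nu,\av{|w|^{p+1}}^{\frac1{p+1}}\av{u^{p+1}}^{\frac p{p+1}}\big)=o(Y).
\end{equation}

\medskip
\noindent{\bf Step 2:} Local conservation laws.

Put $V=u_{\leq1}$, $h=u_{>1}$, and
\[
U(V,h)=\frac{(V+h)^{p+1}-V^{p+1}}{p+1}-V^ph,\qquad N=\partial_hU=u^p-V^p.
\]
Write $U_V=\partial_VU$ and $G=P_1(u^p)-V^p$. Then
\[
V_t=\p(D^\alpha V+V^p+G),\qquad h_t=\p(D^\alpha h+N-G).
\]
Since $hN_x=(hN-U)_x+U_VV_x$, the density $h^2$ has flux and source
\begin{equation}\label{massflux}
\begin{aligned}
j_1&=(hD^\alpha h)[z]+\int h\,\p[D^\alpha,B_z]h+2(hN-U)[z],\\
T_1&=2U_VV_x-2hG_x.
\end{aligned}
\end{equation}
The energy density of $h$ is $e=\frac12hD^\alpha h+U$. The gradient of $\int B_ze$ with respect to $h$ is $B_z(D^\alpha h+N)+\frac12[D^\alpha,B_z]h$. So $e$ has flux and source
\begin{equation}\label{energyflux}
\begin{aligned}
j_2&=\tfrac12(D^\alpha h+N)^2[z]+\tfrac12\int(D^\alpha h+N-G)\,\p[D^\alpha,B_z]h,\\
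T_2&=U_VV_t-(D^\alpha h+N)G_x.
\end{aligned}
\end{equation}

Next let $W=u_{\leq\kappa}$, $G_\kappa=P_\kappa(u^p)-W^p$ and $e_\kappa=\frac12\ell_\kappa+\frac1{p+1}W^{p+1}$. We have $W_t=\p(D^\alpha W+W^p+G_\kappa)$. Apply Lemma \ref{comm}(b) with $f=g=D^{\alpha/2}W$ and $\beta=\alpha$, and again with $f=D^{\alpha/2}W$, $g=W^p+G_\kappa$ and $\beta=\alpha/2$. We find that $e_\kappa$ has a flux and source with
\begin{equation}\label{lowflux}
|j_3|\lesssim\big(\kappa^{\alpha/4}\ell_\kappa+W^{2p}+G_\kappa^2\big)[z],\qquad T_3=W^p\p G_\kappa-G_\kappa\p D^\alpha W.
\end{equation}
The constant here is independent of $\kappa$ and $L$.

Finally, quadratic densities of bands have sources of the form
\[
T_4=Q_1u\cdot\p Q_2(u^p),
\]
where $Q_1,Q_2$ have real, even, smooth symbols with compact support in $\R\setminus\{0\}$.

Let $T$ be one of these four sources. We call $b(t,x)$ a \emph{test weight} if $\|b\|_\infty\lesssim1$, its spectrum lies in a small enough interval about $0$ (depending only on $T$), and $|b_x|\lesssim\av{\varrho_\nu}$ for a fixed $\nu$. For $T=T_1$ we also allow $|b_x|\lesssim\av{\ell_\kappa+u^{p+1}}$.

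\begin{lemma}\label{source}
If $b$ is a test weight, then $|\int_J\int bT|\lesssim\|b\|_\infty Y+o(Y)$.
\end{lemma}

\begin{proof}
We regard $T=T[u]$ as a sum of multilinear expressions in $u$, of degrees $p+1$ and $2p$. Let $R$ be large.

\emph{Frequencies above $R$.} Each $T$ is a sum of products $F_1F_2$, where $F_1$ has degree $1$ or $p$ and $F_2$ has degree $p$. In each product one factor has spectrum in a fixed compact set. So there is a fixed $\nu_0\geq2$ such that applying $P_{\nu_0}$ to both factors does not change $\int bF_1F_2$. After this, the factors of degree $1$ are $O(\av{\ell_{2\nu_0}}^{1/2})$, and they are the same for $u$ and $u_{\leq R}$. The factors of degree $p$ are $O(\av{u^{p+1}}^{1/2})$, for both $u$ and $u_{\leq R}$.

Let $F$ be a factor of degree $p$. Each term of $F[u]-F[u_{\leq R}]$ contains $u_{>R}$. Its output frequency is bounded, so we may assume that a second input has frequency $\gtrsim R$. On each unit interval, put these two inputs in $L^{2(p+1)/3}$ and the others in $L^{p+1}$. Lemma \ref{sobolev} gives
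\[
|F[u]-F[u_{\leq R}]|\lesssim R^{-c}\av{\varrho_{8\nu_0}}\av{u^{p+1}}^{\frac{p-2}{p+1}}\lesssim R^{-c}\av{\varrho_{8\nu_0}}\av{u^{p+1}}^{1/2},
\]
where we used $p\geq5$. By Cauchy--Schwarz and \eqref{b1},
\begin{equation}\label{veryhigh}
\Big|\int_J\int b\,(T[u]-T[u_{\leq R}])\Big|\lesssim R^{-c}\|b\|_\infty Y,
\end{equation}
with a constant independent of $R$. From here on constants may depend on $R$.

\emph{Decomposition of $T[u_{\leq R}]$.} There is a fixed $\rho\leq1/2$ with $T[u_{\leq\rho}]=0$; for $T_1$ we take $\rho=1/2$. We may therefore multiply the symbol of $T$ by $1-\prod_j\zeta(\xi_j/\rho)$. We require the spectrum of $b$ to lie in $[-\rho/2,\rho/2]$. Then only frequencies with $\max|\xi_j|\geq\rho$ and $|\theta|\leq\rho/2$ contribute, where $\theta=\sum\xi_j$. Among them are two frequencies of opposite signs and of size at least $\rho/(4p)$.

The part of degree $2p$ has a smooth symbol. It is thus a rapidly convergent superposition of products of translates, in which two factors are bands and $2p-2>p+1$ factors are $o(1)$ in $L^\infty$. By \eqref{b1} it contributes $o(Y)$.

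In the part of degree $p+1$, the two frequencies have size at least $\rho/(2p)$. Let $\rho'$ be the largest dyadic number not exceeding $\rho/(64p)$. Split each input into $v=u_{\leq\rho'}$ and the bands $u_\lambda^\pm$, $\rho'<\lambda\leq R$. In each contributing term we can label the inputs so that the first two are bands $w_1,w_2$ with spectra in $\xi\geq8\rho'$ and $\xi\leq-8\rho'$.

\emph{Total derivatives.} Consider a symbol $\theta|\xi_j|^\beta m(\xi)$, with $m$ smooth and $\beta\in\{0,\alpha\}$. After an integration by parts it contributes $\int_J\int b_xF$. Here $F$ is a rapidly convergent superposition of products of translates of $w_1$, $w_2$, and $p-1$ further factors, each a band, $v$ or $D^\alpha v$. Thus
\[
|F|\lesssim\av{|w_1|^{p+1}}^{\frac1{p+1}}\av{u^{p+1}}^{\frac p{p+1}}\qquad\text{and}\qquad|F|\leq o(1)\av{\varrho_{4\rho'}}.
\]
If $|b_x|\lesssim\av{\varrho_\nu}$, we use the first bound and \eqref{b4}. For the additional weights allowed for $T_1$, we use the second bound and \eqref{b1}, noting that $\kappa\leq\rho'$. In both cases the contribution is $o(Y)$.

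\emph{The remaining symbol.} Up to such total derivatives and symmetrization, the part of degree $p+1$ is a sum of terms with symbols
\begin{equation}\label{model}
m(\xi)\sum_{j=1}^{p+1}\xi_j\psi(\xi_j).
\end{equation}
Here $m$ is smooth, and $\psi$ is $|\xi|^\beta$ times a smooth even function, with $\beta\in\{0,\alpha\}$. For $T_4$ and $T_3$, this follows on replacing $\xi_2+\dots+\xi_{p+1}=\theta-\xi_1$ by $-\xi_1$ in the multiplier acting on $u^p$. The same applies to
\[
T_1=2h\,\p(1-P_1)(u^p)-2(hN-U)_x.
\]
The part of $T_2$ of degree $p+1$ is
\[
D^\alpha h\;\p(1-P_1)(u^p)-(ND^\alpha h)_x+\big(N\p D^\alpha h+U_V\p D^\alpha V\big).
\]
The last bracket is the derivative of $U$ along the linear flow, so it has the form \eqref{model} with $\psi=|\xi|^\alpha$.

Modulo a total derivative, the sum in \eqref{model} equals $\sum_{j\neq2}\xi_j(\psi(\xi_j)-\psi(\xi_2))$. If the $j$-th input is $v$, the $j$-th term contains $v_x$ or $D^\alpha v_x$. We pair this factor with $w_1$.

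Suppose that the $j$-th input is a band. If its spectrum is negative, we first insert $\pm\psi(\xi_1)$. We are left with differences $\psi(\xi_k)-\psi(\xi_l)$ for bands of opposite signs. Since $\psi$ is even, each is a smooth multiple of $\xi_k+\xi_l$. If at least three inputs are bands, we take this differentiated product as our pair. If only $w_1$ and $w_2$ are bands, we use $\xi_1+\xi_2=\theta-\sum_{j\geq3}\xi_j$ to return to the previous case.

In every case $p-1$ factors lie outside the pair, and one of them is a band $w$. Up to polynomial factors in the translations, the square of their product is bounded by
\[
\av{u^{p+1}}^{\frac{2p-4}{p+1}}\av{|w|^2}\lesssim\av{u^{p+1}}\av{|w|^2},
\]
whose integral is $\lesssim Y$ by \eqref{b1}. We expand the remaining smooth symbol in translations and use Cauchy--Schwarz. Together with \eqref{veryhigh}, this gives
\begin{equation}\label{sourcebound}
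\Big|\int_J\int bT\Big|\leq\|b\|_\infty\big(CR^{-c}Y+C_R(\Pi Y)^{1/2}\big)+o(Y)
\end{equation}
for each fixed large $R$. Here $\Pi$ is a finite sum of terms of two kinds: the left side of \eqref{b2} for a pair of bands, and $\B(|w_1|^2,v_x^2)$. Lemma \ref{basic} gives $\Pi\lesssim Y$, and the proof is complete.
\end{proof}

\noindent{\bf Step 3:} The sources are small.

\begin{lemma}\label{small}
If $b$ is a test weight, then $\int_J\int bT=o(Y)$.
\end{lemma}

\begin{proof}
Let $w=Qu$ be a band with real even symbol, and let $L$ be large. The functional $\mathcal I(w^2,\frac12wD^\alpha w)$ is $O(\|w\|_2^4)=o(Y)$. Its derivative is $\mathcal L[w]$ plus terms $\int bT_4$, where $b$ is a multiple of $A*w^2$ or $A*(wD^\alpha w)$. These are test weights with $\|b\|_\infty=o(1)$. Lemmas \ref{linear} and \ref{source} give
\begin{equation}\label{band}
\int_J\iint\chi_0(x-y)|\Theta_\alpha[w]|^2=o(Y).
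\end{equation}

We claim that $\Pi=o(Y)$ in \eqref{sourcebound}, for fixed $R$. For terms of the first kind, take the symbol of $Q$ equal to $1$ on the spectra of the two bands. Then repeat the proof of \eqref{b2}, starting from \eqref{band}.

For terms of the second kind, write $v=u_{\leq\mu}+(v-u_{\leq\mu})$ with $\mu\leq\kappa\rho'/2$. The kernel of $\p D^{-\alpha/2}P_\mu$ is bounded by a constant times
\[
\mu^{2-\alpha/2}(1+\mu|x|)^{-2+\alpha/2}\lesssim\mu^{1/4}\chi_0(x).
\]
So the first part contributes at most $C\mu^{1/2}\B(\varrho_{\rho'},\ell_{\kappa\rho'})\leq C'\mu^{1/2}Y$, with $C'$ independent of $\mu$. The second part is a band whose frequencies are separated in modulus from those of $w_1$. For fixed $\mu$ it contributes $o(Y)$, by \eqref{band} and (M). Since $\mu$ is arbitrary, the claim follows.

The lemma now follows from \eqref{sourcebound}, choosing first $R$ and then $K$ and $\delta$.
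\end{proof}

Taking $b=1$ and $T=T_1$, we obtain
\begin{equation}\label{mass}
m_*:=\sup_J\|h\|_2^2\leq\|h(t_0)\|_2^2+o(Y).
\end{equation}

\medskip
\noindent{\bf Step 4:} The interaction of high and low frequencies.

\begin{lemma}\label{highlow}
We have $\B(\varrho_1,\ell_\kappa+V^{p+1})\lesssim m_*+o(Y)$.
\end{lemma}

\begin{proof}
We apply \eqref{interaction} to $\mathcal I(h^2,e_\kappa)$, which is $O(m_*)$. The function $U$ is convex in $h$ and vanishes at $h=0$, so $hN-U\geq0$. By Lemma \ref{comm}(a), $j_1\geq c\varrho_1[z]$ and $h^2[z]\leq C\varrho_1[z]$ for large $L$, with constants depending only on $\alpha$. We now fix $\kappa$ so small that \eqref{lowflux} gives
\[
j_1e_\kappa[z]-h^2[z]j_3\geq\tfrac c2\varrho_1[z]e_\kappa[z]-C\varrho_1[z]\,(W^{2p}+G_\kappa^2)[z].
\]
We then fix $L$ so large that $A*e_\kappa$ and $A*h^2$ are test weights for $T_1$ and $T_3$, respectively. The sources contribute $o(Y)$ by Lemma \ref{small}.

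Interpolation between $L^2$ and $L^{p+1}$ gives $\|u_{>1}\|_p=o(1)$, so $\|G_\kappa\|_\infty=o(1)$. Also $|G_\kappa|^{(p+1)/p}\lesssim\av{u^{p+1}}$. Hence $W^{2p}+G_\kappa^2\leq o(1)\av{u^{p+1}}$, and this term contributes $o(Y)$ as well. Integrating in $z$ and $t$, we find
\[
\B(\varrho_1,e_\kappa)\lesssim m_*+o(Y).
\]
Finally $V-W$ is a band, to which \eqref{b3} applies.
\end{proof}

\noindent{\bf Step 5:} The interaction of high frequencies with each other.

Here the nonlinearity is not a perturbation, since $h$ may have large energy.

\begin{lemma}\label{highhigh}
We have
\[
\B(\varrho_1,h^{p+1})+\int_J\iint\chi_0(x-y)|\Theta_\alpha[h]|^2\lesssim m_*+o(Y).
\]
\end{lemma}

\begin{proof}
We apply \eqref{interaction} to $\mathcal I(h^2,e)$, with a new large $L$. We have $\|h\|_{H^{\alpha/2}}\lesssim1$ and $0\leq U\lesssim h^2+h^{p+1}$. Multiplication by translates of $A$ is bounded on $H^{\alpha/2}$, so $\|A*e\|_\infty\lesssim1$. Lemmas \ref{sobolev} and \ref{comm}(a) give $|\chi*e|\lesssim\av{\varrho_1}$. Thus $A*e$ and $A*h^2$ are test weights, the functional is $O(m_*)$, and
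\begin{equation}\label{production}
\int_J\int\big(h^2[z]j_2-j_1e[z]\big)\,dz\,dt\lesssim m_*+o(Y).
\end{equation}

In the term of $j_2$ containing $G$, we may replace $h$ by a band $w$, because $G$ and $B_z$ have bounded spectra. That term is then $O\big((\av{|w|}\av{|u|^p})[z]\big)$. By \eqref{b4} it contributes $o(Y)$ to \eqref{production}, and we drop it.

Fix $t$ and $z$, and put
\[
M=h^2[z],\quad a=(hD^\alpha h)[z],\quad q=(hN)[z],\quad\mathcal U=U[z],\quad\mathcal P=h^{p+1}[z].
\]
Recall that $M\lesssim a\approx\varrho_1[z]$. Define also
\[
X=M(D^\alpha h)^2[z]-a^2,\qquad S=MN^2[z]-q^2,\qquad r=M(ND^\alpha h)[z]-aq.
\]
Project $D^\alpha h$ and $N$ onto the orthogonal complement of $h$ in $L^2(\phi_z\,dx)$. The Cauchy--Schwarz inequality then gives $X,S\geq0$ and $r^2\leq XS$.

We write $\mathcal E$ for any quantity bounded by $CL^{-\alpha}\mathcal P+C_LV^{p+1}[z]$, with $C$ independent of $L$. By Young's inequality,
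\[
q=\mathcal P+\mathcal E,\qquad\mathcal U=\frac{\mathcal P}{p+1}+\mathcal E.
\]
The terms of $2(Mj_2-j_1e[z])$ that contain neither $N$ nor $U$ integrate in $z$ to $2\mathcal L[h]$. By \eqref{massflux}, \eqref{energyflux} and Lemma \ref{comm}(a), the sum of the others is
\begin{align*}
\mathcal N&=(2+\alpha)M(ND^\alpha h)[z]+MN^2[z]-2(1+\alpha)a\,\mathcal U\\
&\qquad-2(q-\mathcal U)(a+2\mathcal U)+a\mathcal E\\
&=(2+\alpha)r+S+\alpha a(q-2\mathcal U)+(q-2\mathcal U)^2+a\mathcal E.
\end{align*}
Since $\frac{p-1}{p+1}\geq\frac23$, we obtain
\begin{equation}\label{Nlower}
\mathcal N\geq(2+\alpha)r+S+\tfrac{2\alpha}3a\mathcal P+a\mathcal E.
\end{equation}

We need a lower bound for $r$. By convexity,
\[
N(x)(h(x)-h(y))\geq U(V(x),h(x))-U(V(x),h(y)).
\]
As in \cite{CC}, we integrate this against $|x-y|^{-1-\alpha}dy$. Writing $U=\sum_{j=2}^{p+1}c_jV^{p+1-j}h^j$, we get
\[
(ND^\alpha h)[z]\geq\sum_jc_j\int h^jD^\alpha\big(\phi_zV^{p+1-j}\big).
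\]
The term $j=p+1$ is $O(L^{-\alpha}\mathcal P)$. For $j\leq p$, the function $\phi_zV^{p+1-j}$ has bounded spectrum, so its image under $D^\alpha$ is $O(\av{\phi_z|V|^{p+1-j}})$. Young's inequality, with a small parameter depending on $L$, shows that these terms are also of type $\mathcal E$. Hence $r\geq-a\mathcal P+a\mathcal E$.

Now $(1+\alpha/4)^2X+S\geq(2+\alpha/2)|r|$. Combining this with \eqref{Nlower},
\begin{align*}
(1+\alpha/4)^2X+\mathcal N&\geq\tfrac\alpha2\min(r,0)+\tfrac{2\alpha}3a\mathcal P+a\mathcal E\\
&\geq\tfrac\alpha6a\mathcal P+a\mathcal E\geq\tfrac\alpha8a\mathcal P-C_L\,aV^{p+1}[z]
\end{align*}
for large $L$. On the other hand $(1+\alpha/4)^2\leq1+9\alpha/16$. For large $L$, Lemma \ref{linear} therefore gives
\[
2\mathcal L[h]\geq(1+\alpha/4)^2\int X\,dz+\frac\alpha2\iint\chi(x-y)|\Theta_\alpha[h]|^2.
\]
We fix such an $L$ and insert the last two inequalities in \eqref{production}. The negative term is $O(\B(\varrho_1,V^{p+1}))$, which is controlled by Lemma \ref{highlow}.
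\end{proof}

By (M), the weighted norm of $\Theta_\alpha[h]$ controls that of $\Theta_{\alpha/2}[h]$. Thus \eqref{mass} and Lemmas \ref{highlow} and \ref{highhigh} bound every term of $Z_1$ as in \eqref{goal}. This completes the proof of Theorem \ref{tail}.

\section{Global existence in $H^s$ and in the energy space}

We use the classical local theory, which does not rely on dispersion; see \cite{ABFS,KP}. For $s>3/2$ and $u_0\in H^s$, there is a unique maximal solution $u\in C([0,T);H^s)$. It conserves mass and energy. If $T<\infty$, then $\|u(t)\|_{W^{1,\infty}}$ is unbounded on $[0,T)$. Negative times follow from the symmetry $(t,x)\mapsto(-t,-x)$.

The mass and energy bound $u$ in $H^{\alpha/2}\cap L^{p+1}$, and hence $u_t$ in $H^{-2}$. By interpolation there is $c>0$ such that
\begin{equation}\label{holder}
\|u(t)-u(t')\|_2\lesssim|t-t'|^c,
\end{equation}
with a constant depending only on the mass and energy.

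\medskip
\noindent{\bf Step 1:} Persistence of small tails.

Fix $\gamma\geq2$ and a bound $E_0$ for the mass and energy. Let $K$ and $\delta$ be given by Theorem \ref{tail}, and put
\[
d_\lambda(t)=\lambda^\alpha\|u_{>\lambda}(t)\|_2^2.
\]

\begin{lemma}\label{persist}
For each $\delta_1>0$ there is $\delta_0>0$, and for each $\lambda_0\geq1$ there is then $\tau>0$, with the following property. Let $u\in C(J;H^s)$ be a solution with mass and energy at most $E_0$. Let $|J|\leq\tau$, $t_0\in J$ and $K\lambda_0\leq\Lambda<\infty$. Suppose that $d_\lambda(t_0)\leq\delta_0$ for $\lambda_0\leq\lambda\leq\Lambda$. Then for these $\lambda$ and all $t\in J$, we have $d_\lambda(t)\leq\delta_1$ and
\begin{equation}\label{envelope}
d_\lambda(t)\lesssim(K\lambda_0/\lambda)^{\gamma-\alpha}+\max_{\lambda_0\leq\nu\leq\lambda}(\nu/\lambda)^{\gamma-\alpha}d_\nu(t_0).
\end{equation}
Neither $\delta_0$, $\tau$ nor the implicit constant depends on $\Lambda$ or $u$.
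\end{lemma}

\begin{proof}
We may assume $\delta_1\leq\min(1,K^{-\alpha}\delta)$. Put $x_\lambda=\lambda^\alpha Z_\lambda$, so that $x_\lambda\geq\sup_Jd_\lambda$. The time integrals in $Z_\lambda$ are at most $C(\lambda,E_0)|J|$. By \eqref{holder}, we can therefore choose $\tau$ so that $x_\lambda\leq3\delta_0$ for $\lambda_0\leq\lambda\leq K\lambda_0$.

Suppose first that $d_\lambda\leq\delta_1$ on $J$ for $\lambda_0\leq\lambda\leq\Lambda$. Let $K\lambda_0<\lambda\leq\Lambda$. Since $2s_c\leq\alpha$, the rescaled solution \eqref{scaling} satisfies
\[
E(u^{[\lambda]})\leq E_0,\qquad\|(u^{[\lambda]})_{>1/K}\|_2^2\leq K^\alpha\sup_Jd_{\lambda/K}\leq\delta.
\]
Theorem \ref{tail} gives
\[
x_\lambda\leq Cd_\lambda(t_0)+\tfrac12\max_{\lambda/K\leq\nu\leq\lambda}(\nu/\lambda)^{\gamma-\alpha}x_\nu.
\]
Multiply by $\lambda^{\gamma-\alpha}$, take the maximum over frequencies up to $\lambda$, and absorb the last term. We obtain
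\[
x_\lambda\leq6\delta_0\min(1,K\lambda_0/\lambda)^{\gamma-\alpha}+2C\max_{\lambda_0\leq\nu\leq\lambda}(\nu/\lambda)^{\gamma-\alpha}d_\nu(t_0).
\]
This implies \eqref{envelope}. It also gives $d_\lambda\leq\delta_1/2$ on $J$ if we take $\delta_0=\delta_1/(12+4C)$.

The same reasoning applies on every subinterval of $J$ containing $t_0$. Only finitely many $\lambda$ are involved, so a continuity argument removes the assumption $d_\lambda\leq\delta_1$.
\end{proof}

Let $\delta_0$ be given by the lemma for $\delta_1=1$. Let $\delta_0'$ be given by the lemma for $\delta_1=\delta_0/2$. Once $\lambda_0$ is chosen, $\tau$ will denote the smaller of the two corresponding times.

\medskip
\noindent{\bf Step 2:} There is no blow-up.

\begin{proof}[Proof of Theorem \ref{main}]
Take $\gamma=2s$, and suppose that $T<\infty$. By \eqref{holder}, $u(t)$ converges in $L^2$ to some $u_T$ as $t\to T$. The energy bound gives $u_T\in H^{\alpha/2}$. So we can choose $\lambda_0$ such that
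\[
\lambda^\alpha\|(u_T)_{>\lambda}\|_2^2\leq\delta_0'/2\qquad\text{for all }\lambda\geq\lambda_0.
\]
Put $t_1=\max(0,T-\tau)$.

Let $\Lambda\geq K\lambda_0$. If $t_0\in(t_1,T)$ is close enough to $T$, then $d_\lambda(t_0)\leq\delta_0'$ for $\lambda_0\leq\lambda\leq\Lambda$. Lemma \ref{persist} on $[t_1,t_0]$ gives $d_\lambda(t_1)\leq\delta_0/2$ for these $\lambda$. But $t_1$ does not depend on $\Lambda$, so this bound holds for every $\lambda\geq\lambda_0$.

We now apply the lemma forward from $t_1$. Since $u(t_1)\in H^s$, we have $d_\nu(t_1)\lesssim\nu^{\alpha-2s}$. Then \eqref{envelope} gives
\[
\sup_{t_1\leq t<T}\|u_{>\lambda}(t)\|_2\lesssim\lambda^{-s}\qquad\text{for all }\lambda\geq\lambda_0.
\]
Since $s>3/2$, this bounds $u$ in $W^{1,\infty}$ on $[t_1,T)$, which is a contradiction.
\end{proof}

\noindent{\bf Step 3:} Passage to the limit for data of finite energy.

\begin{proof}[Proof of Theorem \ref{rough}]
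Let $u^{(n)}$ be the global solution with data $P_{2^n}u_0$. The masses and energies of these solutions are bounded. Let $b$ be smooth, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. With $\omega(\xi)=\xi|\xi|^\alpha$ we have $|\omega(\xi)-\omega(\eta)|\lesssim|\xi-\eta|(|\xi|+|\eta|)^\alpha$. For $R\geq1$ this gives
\[
\Big|\frac d{dt}\int b(x/R)(u^{(n)})^2\Big|\lesssim R^{-1}\big(\|u^{(n)}\|_{H^{\alpha/2}}^2+\|u^{(n)}\|_{p+1}^{p+1}\big).
\]
So the mass is tight on bounded time intervals. By \eqref{holder} and the Arzel\`a--Ascoli theorem, a subsequence converges in $L^2$, locally uniformly in time. The limit $u$ lies in $H^{\alpha/2}$ at every time. By interpolation the convergence also holds in $L^p$, so $u$ solves \eqref{eq}.

Let $\mathcal T$ be the set of times at which $u^{(n)}(t)\to u(t)$ in $H^{\alpha/2}$. It contains $0$. Take $\gamma=2$ and any $t_*\in\R$. Choose $\lambda_0$ with $\lambda^\alpha\|u_{>\lambda}(t_*)\|_2^2\leq\delta_0'/2$ for all $\lambda\geq\lambda_0$, and let $J$ be the interval of length $\tau$ centered at $t_*$. For fixed $\Lambda$ and large $n$, Lemma \ref{persist} applies to $u^{(n)}$ from the time $t_*$. Letting $n\to\infty$ and then $\Lambda\to\infty$, we find
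\[
\lambda^\alpha\|u_{>\lambda}(t)\|_2^2\leq\delta_0/2\qquad\text{for }t\in J,\ \lambda\geq\lambda_0.
\]

Suppose that $J$ contains some $t_0\in\mathcal T$. Then the sequences $(d_\lambda(t_0))_{\lambda\geq\lambda_0}$ formed from $u^{(n)}$ converge in $\ell^1$. For large $n$ they are bounded by $\delta_0$, so \eqref{envelope} holds for $u^{(n)}$ and all $\lambda\geq\lambda_0$. Summing it, we get
\[
\lim_{\Lambda\to\infty}\limsup_{n\to\infty}\ \sup_{t\in J}\sum_{\lambda\geq\Lambda}\lambda^\alpha\|u^{(n)}_{>\lambda}(t)\|_2^2=0.
\]
Therefore $u^{(n)}\to u$ in $C(J;H^{\alpha/2})$, and $J\subset\mathcal T$.

It follows that $\mathcal T$ is open and closed, so $\mathcal T=\R$, and the convergence in $H^{\alpha/2}$ is locally uniform. Mass and energy are continuous on $H^{\alpha/2}$, so $u$ conserves both.
\end{proof}

\section{Discussion}

We have shown that, for odd $p\geq5$ and $\alpha<1$, the dispersion in \eqref{eq} prevents singularities whenever the energy is subcritical or critical.

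\subsection{Remarks on the Hypotheses}

The defocusing sign gives the energy bound, the inequality $hN-U\geq0$, and the positivity in Lemma \ref{highhigh}. The lower bound on $\alpha$ enters through Lemma \ref{sobolev} and the rescaling in Lemma \ref{persist}.

The condition $p\geq5$ is used mainly in the form $2p-4\geq p+1$. It allows the potential energy to control the factors outside the distinguished pair in Lemma \ref{source}. Our proof therefore does not cover the cubic equation, whose energy-critical exponent is $\alpha=1/2$.

\subsection{Remaining Questions}

In the proof of Theorem \ref{main}, the frequency $\lambda_0$ depends on the profile of the solution and not only on its energy. So in the critical case we obtain no rate for the possible growth of $\|u(t)\|_{H^s}$. Theorem \ref{tail} is uniform in the length of the time interval, and we conjecture that these norms remain bounded.

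Theorem \ref{rough} makes no claim of uniqueness. The cancellation in \eqref{model} comes from symmetrizing over copies of a single solution, and it is lost for the difference of two solutions. We do not know whether solutions in $C(\R;H^{\alpha/2})$ are unique.

\end{document}
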